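\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Analyticity of fractional $p$-harmonic functions]{On the regularity of fractional $p$-harmonic functions: Analyticity away from critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the level sets of a $C^{1,\alpha}$ solution of the fractional $p$-Laplace equation are real analytic near every point where the gradient does not vanish. This holds for all $1<p<\infty$ and $0<s<1$, and no regularity of the exterior values is required. The solution itself is analytic there if $p$ is an even integer, or if the level is regular in a global sense. Together with the gradient estimate in \cite{GJS} and a counterexample, this settles the range $2\le p<2/(1-s)$: all fractional $p$-harmonic functions are analytic off their critical sets if and only if $p$ is an even integer. The proof combines deformations of the independent variable with Cauchy's method of majorants.
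\end{abstract}

\maketitle

\section{Introduction}

Hilbert's nineteenth problem asks whether the solutions of regular variational problems are analytic. For local energies the search for an answer shaped much of elliptic regularity theory. Energies with long-range interactions, which occur in probability, in the theory of phase transitions and in geometry, raise the same problem again, and there it is far less understood.

The basic nonlinear example is the Gagliardo energy
\[
\iint \frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\dd x\dd y,\qquad 1<p<\infty,\quad 0<s<1.
\]
Up to a constant factor, its first variation is the fractional $p$-Laplacian
\[
(-\Delta_p)^s u(x)=\mathrm{p.v.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\dd y .
\]
Weak solutions of $(-\Delta_p)^su=0$ in an open set $\Omega\subset\R^n$ are called $(s,p)$-harmonic. Classical $p$-harmonic functions have H\"older continuous gradients \cite{U68,D83}, and by Hopf's theorem \cite{H32} they are analytic wherever the gradient is nonzero (cf.~\cite{L77}). One is thus led to two questions. Do $(s,p)$-harmonic functions have a continuous gradient? And are they analytic where it does not vanish?

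The first question has received much attention. H\"older continuity is due to Di Castro, Kuusi and Palatucci \cite{DKP16}. Higher Sobolev and H\"older regularity was obtained in \cite{BL17,BLS18,BDLMS,DKLN}, and Lipschitz estimates by Biswas and Topp \cite{BT}. These developments led to the following result.

\begin{thm}[Giovagnoli, Jesus and Silvestre \cite{GJS}]\label{thm:GJS}
Let $2\le p<2/(1-s)$. There is an $\alpha>0$ such that every $(s,p)$-harmonic function $u$ in $\Omega$ belongs to $C^{1,\alpha}_{\mathrm{loc}}(\Omega)$. If $|u|\le1$ on $\R^n$, then its $C^{1,\alpha}$-norm on any ball $B\Subset\Omega$ is bounded independently of $u$.
\end{thm}

In this article we treat the second question. For $p=2$ the equation is linear and the answer is classical. For more general kernels, Gevrey regularity was shown by Albanese, Fiscella and Valdinoci \cite{AFV15} and analyticity by Blatt \cite{B22}. In a quasilinear setting, Blatt and Vorderobermeier \cite{BV19} and Vorderobermeier \cite{V21} proved the analyticity of critical points of knot energies. They write the integrands as analytic functions of difference quotients and apply Cauchy's method of majorants, two devices that we also use.

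The fractional $p$-Laplacian has a difficulty that is absent from these problems. Unless $p$ is an even integer, the function $|t|^{p-2}t$ is not smooth at $t=0$. In the local equation the condition $\nabla u\neq0$ keeps us away from this singularity. In the nonlocal equation it does not, because $u(x)-u(y)$ vanishes whenever $y$ lies on the level set through $x$. Moreover, $u$ may return to the same level outside $\Omega$, where it is arbitrary. To our knowledge, even $C^\infty$-regularity near noncritical points has been undecided for $p\ne2$.

It turns out that the answer depends on the direction: the singularity is never felt along a level set, but it can be felt across one. We call $t_0$ a \emph{globally regular value} of $u$ if $\{x\in\Omega: u(x)=t_0\}$ is compact, $\nabla u\ne0$ on this set, and
\[
\essinf_{\R^n\setminus N}|u-t_0|>0
\]
for each of its neighbourhoods $N$. Our main result reads as follows.

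\begin{thm}\label{main}
Let $1<p<\infty$, $0<s<1$ and $0<\alpha<1$. Let $u\in C^{1,\alpha}_{\mathrm{loc}}(\Omega)$ be a weak solution of
\begin{equation}\label{eq}
(-\Delta_p)^su=f(x,u)\quad\text{in }\Omega,
\end{equation}
where $f=f(x,t)$ is real analytic near the graph of $u|_\Omega$. If $sp<p-2$, assume also that $\partial_tf\le0$ on this graph. Let $x_0\in\Omega$ satisfy $\nabla u(x_0)\neq0$, and put $t_0=u(x_0)$.
\begin{enumerate}
\item[(i)] Near $x_0$ the set $\{u=t_0\}$ is a real analytic hypersurface, and the restriction of $\nabla u$ to it is real analytic.
\item[(ii)] If $p$ is an even integer, then $u$ is real analytic near $x_0$.
\item[(iii)] If $t_0$ is a globally regular value, then $u$ is real analytic near $x_0$.
\end{enumerate}
\end{thm}

Part (iii) applies, for instance, to a bounded condenser: if $\Omega$ is bounded and $u\in C(\R^n)$ takes only the values $0$ and $1$ outside $\Omega$, then every regular value in $(0,1)$ is globally regular. Without the extra hypotheses in (ii) or (iii), the solution need not even be smooth, as we show in Theorem~\ref{thm:example}. In combination with Theorem~\ref{thm:GJS} we obtain:

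\begin{cor}\label{maincor}
Let $2\le p<2/(1-s)$. The level sets of every $(s,p)$-harmonic function are real analytic off its critical set. Furthermore, the following are equivalent:
\begin{enumerate}
\item[(a)] $p$ is an even integer;
\item[(b)] every $(s,p)$-harmonic function is real analytic off its critical set;
\item[(c)] every $(s,p)$-harmonic function is of class $C^\infty$ off its critical set.
\end{enumerate}
\end{cor}

Note that outside the setting of Theorem~\ref{thm:GJS} the $C^{1,\alpha}$-regularity in Theorem~\ref{main} is a hypothesis, and that we make no claim at critical points.

\subsubsection*{\textbf{Outline of the article.}}
Instead of varying the values of $u$, we move the points at which they are attained. The factor $|u(x)-u(y)|^{p-2}$ then becomes a fixed weight, and the equation depends analytically on the deformation. This is a form of the partial hodograph transform of Kinderlehrer and Nirenberg \cite{KN77}. We combine it with the introduction of localized translations as parameters, as in Angenent \cite{A90} and Escher, Pr\"uss and Simonett \cite{EPS03}. For local equations with rough nonlinearities, analytic level sets were found by Constantin and Escher \cite{CE11} and by Nadirashvili \cite{N13}.

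Section~\ref{sec:prelim} collects notation and auxiliary facts. In Section~\ref{sec:decomp} we split the equation into a near field and a far field, and in Section~\ref{sec:example} we show that the far field can destroy smoothness. In Section~\ref{sec:deform} we prove that the deformed equation defines a holomorphic map between Banach spaces. Its linearization is estimated in Section~\ref{sec:linear}. Section~\ref{sec:proof} contains the majorant argument and the proof of Theorem~\ref{main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weak solutions}
We write
\[
J(t)=|t|^{p-2}t,\qquad K(h)=|h|^{-n-sp},\qquad \delta w=w(x)-w(y).
\]
In double integrals $h$ stands for $x-y$ and $K$ for $K(h)$. The formula $K(h)=(h\cdot h)^{-(n+sp)/2}$ extends $K$ holomorphically to the points $h+\zeta$ with $h\in\R^n\setminus\{0\}$, $\zeta\in\C^n$ and $|\zeta|<|h|/4$, and there $|K(h+\zeta)|\le CK(h)$.

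A \emph{weak solution} of \eqref{eq} is a measurable function $u$ on $\R^n$ with $u\in W^{s,p}_{\mathrm{loc}}(\Omega)$ and
\begin{equation}\label{tail}
\int_{\R^n}\frac{|u(y)|^{p-1}}{(1+|y|)^{n+sp}}\dd y<\infty
\end{equation}
such that
\[
\frac12\iint J(\delta u)\,\delta\psi\,K\dd x\dd y=\int f(x,u)\psi\dd x\qquad\text{for all }\psi\in C_c^\infty(\Omega).
\]
By mollification we may take $\psi\in C^1_c(\Omega)$.

The kernel of the linearized operator has the homogeneity of $|h|^{p-2}K(h)=|h|^{-n-\sigma}$, where
\[
\sigma:=sp-p+2<2 .
\]
We distinguish the ranges $\sigma>1$, $0<\sigma\le1$ and $\sigma\le0$. In the last range we have $p>2$. For $p>2$ we put $\kappa:=\min\{1,p-2\}$.

\begin{lem}\label{lem:shell}
Let $u\in C^1(\Omega)$, let $U\Subset\Omega$ be open with $\nabla u\ne0$ on $\overline U$, and let $-1<a\le0$. Then
\[
\int_{U\cap B_\rho(z)}|\tau-u(y)|^a\dd y\le C\rho^{n+a}\qquad\text{for all }z\in\overline U,\ \tau\in\R,\ \rho>0 .
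\]
\end{lem}
\begin{proof}
For small $\rho$, the derivative of $u$ in the direction of $\nabla u(z)$ has a uniform positive lower bound on $B_\rho(z)$. Thus the integral over each chord in this direction is at most $C\rho^{1+a}$, and Fubini's theorem applies. For the remaining $\rho$ we cover $\overline U$ by finitely many small balls.
\end{proof}

Put $\omega(x,y):=|\delta u|^{p-2}$ if $p<2$, and $\omega(x,y):=|h|^{p-2}$ if $p\ge2$. Then $J'(\delta u)\le C\omega$ on $U\times U$, and
\begin{equation}\label{shell}
\int_{U\cap\{\rho\le|x-y|\le2\rho\}}\omega\,K\dd y\le C\rho^{-\sigma}\qquad(x\in U,\ \rho>0).
\end{equation}

\subsection{H\"older spaces}
Throughout we fix an exponent $0<\beta<\alpha\min\{1,p-1\}$ such that
\begin{equation}\label{beta}
\beta<\sigma-1\ \text{ if }\sigma>1,\qquad \beta<\min\{\sigma,sp\}\ \text{ if }0<\sigma\le1,\qquad \beta<\kappa\ \text{ if }\sigma\le0 .
\end{equation}
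The H\"older seminorm is denoted by $[\,\cdot\,]_\beta$. For a compact set $Q$, let $\X(Q)$ be the Banach space of all $v\in C^{1,\beta}(\R^n,\C)$ supported in $Q$.

Next we define a Banach space $\Y$ over a bounded open set $U_0$. Its elements are scalar if $\sigma>1$ and $\C^n$-valued otherwise. A \emph{bump of radius $r\le1$} is a function $\psi\in C_c^\infty(B_r(z))$ with $B_r(z)\subset U_0$ and $|\nabla\psi|\le1/r$. If $\sigma>0$, then $\Y$ consists of the distributions $T$ on $U_0$ for which
\[
\|T\|_\Y:=\sup\big\{r^{-n-\gamma}|\langle T,\psi\rangle| : \psi\text{ is a bump of radius }r\le 1\big\}
\]
is finite, where
\[
\gamma:=1+\beta-\sigma\ \text{ if }\sigma>1,\qquad\gamma:=\beta-\sigma\ \text{ if }0<\sigma\le1.
\]
In both cases $\gamma<0$. If $\sigma\le0$, then $\Y$ consists of the functions $T$ on $U_0$ for which
\[
\|T\|_\Y:=\sup|T|+\sup_{0<r=|x-x'|\le1}\frac{|T(x)-T(x')|}{r^\beta\ell(r)}
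\]
is finite. Here $\ell(r):=1$ if $\sigma<0$, and $\ell(r):=1+\log(1/r)$ if $\sigma=0$.

\begin{lem}\label{lem:kernel}
Let $\sigma\le0$, let $U\supset U_0$ be bounded and open, and let $k$ be a measurable function on $U_0\times U$ with
\begin{equation}\label{kernel}
|k(x,y)|\le\frac{\Lambda}{|x-y|^{n+\sigma}},\qquad |k(x,y)-k(x',y)|\le\frac{\Lambda|x-x'|^\kappa}{|x-y|^{n+\sigma+\kappa}},
\end{equation}
the latter for $|x-y|\ge2|x-x'|$. For $Z\in C^\beta(\overline U)$ put $T(x)=\int_Uk(x,y)\,\delta Z\dd y$. Then $\|T\|_\Y\le C\Lambda[Z]_\beta$, and for $r=|x-x'|\le1$ we have
\begin{equation}\label{kernelexp}
\Big|T(x)-T(x')-\big(Z(x)-Z(x')\big)\int_{U\setminus B_{2r}(x)}k(x,y)\dd y\Big|\le\Lambda[Z]_\beta\,r^\beta\ell(r)\,\epsilon(r).
\end{equation}
The function $\epsilon$ is bounded, independent of $k$ and $Z$, and tends to $0$ as $r\to0$.
\end{lem}
\begin{proof}
Clearly $|T|\le C\Lambda[Z]_\beta$. The ball $B_{2r}(x)$ contributes at most $C\Lambda[Z]_\beta r^{\beta-\sigma}$ to $T(x)$ and to $T(x')$. Outside this ball the difference of the two integrands is
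\[
k(x,y)\big(Z(x)-Z(x')\big)+\big(k(x,y)-k(x',y)\big)\big(Z(x')-Z(y)\big).
\]
Let $a=\min\{-\sigma,(\kappa-\beta)/2\}\ge 0$. As $U$ is bounded, the integral of the second summand is at most
\[
C\Lambda[Z]_\beta\, r^\kappa\int_r^\infty\rho^{\beta+a-\kappa-1}\dd\rho\le C\Lambda[Z]_\beta\,r^{\beta+a}.
\]
This gives \eqref{kernelexp} with $\epsilon(r)=Cr^a/\ell(r)$. The bound in $\Y$ follows because the integral of $k$ in \eqref{kernelexp} is at most $C\Lambda\ell(r)$ in absolute value.
\end{proof}

\subsection{Holomorphic maps}
Let $E,F$ be complex Banach spaces, and let $\F$ be a bounded map from an open ball around $0\in E$ into $F$. Suppose that $l\circ\F$ is holomorphic on complex lines for all $l$ in a norming set of functionals on $F$. Then $\F$ is holomorphic (cf.~\cite{AN00,M86}). For $F=\Y$ it therefore suffices to test with bumps or to evaluate at points. If $\F(0)=0$, then by Cauchy's estimates and polarization
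\begin{equation}\label{series}
\F(w)=\sum_{m\ge1}\F_m(w,\dots,w),\qquad\|\F_m\|\le M^m,
\end{equation}
near $0$, with symmetric $m$-linear maps $\F_m$ and some $M>0$.

\subsection{A Liouville theorem}
The following fact is well known (cf.~\cite{RS16}). We include the short classical argument.

\begin{lem}\label{lem:liouville}
Let $0<\sigma<2$ and $\nu\in\R^n\setminus\{0\}$. Let $w\in C^\infty(\R^n,\R)$ be bounded together with each of its derivatives, and suppose that
\begin{equation}\label{frozen}
\iint J'(\nu\cdot h)\,\delta w\,\delta\psi\,K\dd x\dd y=0\qquad\text{for all }\psi\in C_c^\infty(\R^n).
\end{equation}
Then $w$ is constant.
\end{lem}
\begin{proof}
The kernel $k(h)=J'(\nu\cdot h)K(h)$ is even and positive almost everywhere, and $\min\{1,|h|^2\}k(h)$ is integrable. Hence
\[
\int\big(2w(x)-w(x+h)-w(x-h)\big)k(h)\dd h=0
\]
for all $x$. If $w$ is not constant, then after a change of sign $m=\sup\partial_jw>0$ for some $j$. A suitable sequence of translates of $w$ converges in $C^\infty_{\mathrm{loc}}$ to a bounded solution $\bar w$ with $\partial_j\bar w\le m=\partial_j\bar w(0)$. The equation for $\partial_j\bar w$ at the origin forces $\partial_j\bar w\equiv m$, which contradicts the boundedness of $\bar w$.
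\end{proof}

\section{Decomposition of the equation}\label{sec:decomp}

Let $u$ be as in Theorem~\ref{main}. We treat its three parts together and refer to them as cases (i), (ii) and (iii). Put $\Gamma=\{x_0\}$ in cases (i) and (ii), and $\Gamma=\{x\in\Omega:u(x)=t_0\}$ in case (iii). Choose open sets
\[
\Gamma\subset U_0\Subset U_1\Subset U\Subset\Omega\qquad\text{with }\nabla u\ne0\text{ on }\overline U,
\]
and $\eta\in C_c^\infty(U)$ with $0\le\eta\le1$ and $\eta=1$ on $U_1$. We use the abbreviation $\mathrm{d}\pi=\eta(x)\eta(y)\dd x\dd y$. The far field is described by the functions
\begin{align*}
G(x,t)&=\int J(t-u(y))K(x-y)(1-\eta(y))\dd y-f(x,t),\\
b_0(x,t)&=\nabla_xG(x,t)+\int J(t-u(y))K(x-y)\nabla\eta(y)\dd y,\\
b_1(x,t)&=\int J'(t-u(y))K(x-y)(1-\eta(y))\dd y-\partial_tf(x,t).
\end{align*}

\begin{lem}\label{lem:far}
After shrinking $U_0$, there are a complex neighbourhood $\widehat U$ of $\overline{U_0}$ and an $\varepsilon_0>0$ such that $|u-t_0|<\varepsilon_0/2$ on $U_0$ and the following holds for $|t-t_0|<\varepsilon_0$.
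\begin{enumerate}
\item[(a)] The functions $G(\cdot,t)$ and $b_0(\cdot,t)$ are holomorphic and uniformly bounded on $\widehat U$. There is a function $g$ with values in $[1,\infty]$ such that $b_1(\cdot,t)$ is holomorphic and bounded by $g(t)$ on $\widehat U$ whenever $g(t)<\infty$, and
\[
\int_{B_r(z)}g(u(x))\dd x\le Cr^{n+\min\{0,p-2\}}\qquad(B_r(z)\subset U_0,\ r\le1).
\]
\item[(b)] If $p>2$, then $b_0$ and $b_1$ are bounded and $\kappa$-H\"older continuous in $t$, uniformly on $\widehat U$.
\item[(c)] In cases (ii) and (iii), the functions $G,b_0,b_1$ have bounded holomorphic extensions to $\widehat U\times\{t\in\C:|t-t_0|<\varepsilon_0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
The function $f$ is holomorphic near the compact set $\Gamma\times\{t_0\}$. In the integrals only points $y\notin U_1$ occur. For these, $K(\cdot-y)$ is holomorphic on a fixed $\widehat U$, where it and its gradient are bounded by $C(1+|y|)^{-n-sp}$. So (a) follows from \eqref{tail} with
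\[
g(t)=C+C\int|t-u(y)|^{p-2}(1+|y|)^{-n-sp}\dd y .
\]
Indeed, $g$ is bounded if $p\ge2$, and for $p<2$ we use Fubini's theorem and Lemma~\ref{lem:shell}. For (b), note that the $\kappa$-H\"older norms of $J(\cdot-\tau)$ and $J'(\cdot-\tau)$ on a bounded interval are at most $C(1+|\tau|)^{p-1}$. As for (c), in case (ii) the function $J$ is a polynomial of degree $p-1$. In case (iii) we may assume that $|u(y)-t_0|\ge2\varepsilon_0$ for almost every $y\notin U_1$, so that $t\mapsto J(t-u(y))$ extends holomorphically to the disc.
\end{proof}

By Cauchy's estimates we may assume, after shrinking $\widehat U$, that the first derivatives in $x$ satisfy the same bounds.

\begin{lem}\label{lem:local}
For all $\psi\in C^1_c(U_0)$ we have
\begin{equation}\label{E0}
\frac12\iint J(\delta u)\,\delta\psi\,K\dd\pi+\int G(x,u)\psi\dd x=0 .
\end{equation}
If $\sigma\le1$, then also
\begin{equation}\label{E1}
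\frac12\iint J'(\delta u)\,\delta(\nabla u)\,\delta\psi\,K\dd\pi+\int\big(b_0(x,u)+b_1(x,u)\nabla u\big)\psi\dd x=0 .
\end{equation}
If $\sigma\le0$, then for all $x\in U_0$
\begin{equation}\label{E2}
\int J'(\delta u)\,\delta(\nabla u)\,K\,\eta(y)\dd y+b_0(x,u)+b_1(x,u)\nabla u=0 .
\end{equation}
\end{lem}
\begin{proof}
For $x\in U_0$ the function $1-\eta(x)\eta(y)=1-\eta(y)$ vanishes when $y\in U_1$. By antisymmetry,
\[
\frac12\iint J(\delta u)\,\delta\psi\,K\,(1-\eta(x)\eta(y))\dd x\dd y=\int\psi(x)\int J(\delta u)K(1-\eta(y))\dd y\dd x,
\]
which gives \eqref{E0}.

For \eqref{E1}, first let $\psi$ be smooth, and insert $-\nabla\psi$ in \eqref{E0}. Let $J_\varepsilon$ be the odd $C^1$-function with $J_\varepsilon'=\min\{J',1/\varepsilon\}$. Integrating by parts in $x$ for fixed $h$, we get
\begin{multline*}
-\iint J_\varepsilon(\delta u)\,\delta(\nabla\psi)\,K\dd\pi=\iint J_\varepsilon'(\delta u)\,\delta(\nabla u)\,\delta\psi\,K\dd\pi\\
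+2\int\psi(x)\int J_\varepsilon(\delta u)K\,\nabla\eta(y)\dd y\dd x .
\end{multline*}
The first integrand on the right is dominated by $C\omega K|h|^{1+\alpha}$. This is integrable by \eqref{shell}, because $\sigma<1+\alpha$. Hence we may let $\varepsilon\to0$. The same approximation shows that
\[
-\int G(x,u)\nabla\psi\dd x=\int\big(\nabla_xG(x,u)+b_1(x,u)\nabla u\big)\psi\dd x,
\]
where Lemma~\ref{lem:far}(a) provides the domination. This proves \eqref{E1} for smooth $\psi$, and the general case follows by mollification.

If $\sigma\le0$, the integral in \eqref{E2} converges absolutely, and \eqref{E1} says that the left-hand side of \eqref{E2} vanishes as a distribution. It is continuous by Lemmas~\ref{lem:kernel} and~\ref{lem:far}(b).
\end{proof}

\section{The far field as an obstruction to smoothness}\label{sec:example}

The function $G(x,t)$ is always analytic in $x$, but it inherits the singularity of $J$ in $t$ when $u$ is constant on a distant set. This leads to the following example.

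\begin{thm}\label{thm:example}
Let $2<p<2/(1-s)$, and suppose that $p$ is not an even integer. Then in every dimension there is a bounded $(s,p)$-harmonic function in the slab $\{|x_n|<1\}$ that has nonzero gradient at some point but is not of class $C^\infty$ in any neighbourhood of it.
\end{thm}
\begin{proof}
Let $I=(-1,1)$. If a bounded function $w$ on $\R$ is $(s,p)$-harmonic in $I$, then $w(x_n)$ is $(s,p)$-harmonic in the slab. To see this, integrate the weak formulation first in $(x_1,\dots,x_{n-1})$ for fixed $h$, and then in $(h_1,\dots,h_{n-1})$. So we may take $n=1$.

Let $\mathcal W$ be the space of functions in $W^{s,p}(\R)$ that vanish outside $I$. Let $\bar w$ be measurable on $\R$ and Lipschitz on $[-2,2]$, with $|\bar w|\le1$. The energy $\iint_{\R^2\setminus(I^c\times I^c)}|\delta w|^pK$ has a unique minimizer $w$ in $\bar w+\mathcal W$. It satisfies $|w|\le1$ by truncation, and it solves the weak equation for all test functions in $\mathcal W$. Theorem~\ref{thm:GJS} gives uniform $C^{1,\alpha}_{\mathrm{loc}}(I)$-bounds for all these minimizers.

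Let $w_\infty$ be the minimizer for $\bar w_\infty(x)=\max\{-1,\min\{1,x\}\}$. For $0<a<1$ the function $\psi=(w_\infty-w_\infty(\cdot+a))_+$ vanishes outside $(-1,1-a)$. We use it in the equations for $w_\infty$ and $w_\infty(\cdot+a)$ and subtract. Since $J$ is strictly increasing, we find $\psi=0$. Thus $w_\infty$ is nondecreasing. If it were equal to a constant $m$ on $I$, the equation would read
\[
J(m-1)(1-x)^{-sp}+J(m+1)(1+x)^{-sp}=0\qquad(x\in I),
\]
which is impossible. Hence $w_\infty'>0$ on a nondegenerate compact interval $I_0\subset I$. Let $t_0$ be the value of $w_\infty$ at the midpoint of $I_0$. By monotonicity, $|w_\infty-t_0|$ has a positive lower bound outside $I_0$.

For $R>3$ let $\bar w_R=\bar w_\infty$ on $[-R,R]$ and $\bar w_R=t_0$ elsewhere, and let $w_R$ be the corresponding minimizer. Given $\varepsilon>0$, we test both equations with $\psi=(w_R-w_\infty-\varepsilon)_+\mathbf 1_I\in\mathcal W$ and obtain
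\[
\iint\big(J(\delta w_R)-J(\delta w_\infty)\big)\,\delta\psi\,K\dd x\dd y=0 .
\]
The integrand is nonnegative on $[-R,R]^2$, and it is at least $c\,\varepsilon^{p-1}\psi(x)$ on $I\times(2,3)$. The complement of $[-R,R]^2$ contributes at most $CR^{-sp}\int\psi$ in absolute value. Therefore $\psi=0$ for large $R$. Exchanging the roles of $w_R$ and $w_\infty$, we see that $w_R\to w_\infty$ uniformly on $I$, and hence in $C^1(I_0)$. We fix $R$ so large that $w=w_R$ satisfies $w'>0$ on $I_0$, attains the value $t_0$ at an interior point $x_0$ of $I_0$, and stays away from $t_0$ on $[-R,R]\setminus I_0$.

Suppose that $w$ is smooth on an open interval $U\subset I_0$ around $x_0$. Take $\eta\in C^\infty_c(U)$ with $\eta=1$ near $x_0$. The function
\[
m(x,h)=\Big(\int_0^1w'(x+\tau h)\dd\tau\Big)^{p-1}\eta(x+h),
\]
extended by zero for $x+h\notin U$, is smooth. For $x$ near $x_0$, equation \eqref{E0} becomes
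\begin{multline*}
J(w(x)-t_0)\int_{|y|>R}K(x-y)\dd y=\int_0^\infty\frac{m(x,h)-m(x,-h)}{h^{\sigma}}\dd h\\
-\int_{-R}^RJ(w(x)-w(y))K(x-y)(1-\eta(y))\dd y .
\end{multline*}
The first term on the right is smooth in $x$ because $\sigma<2$. The second is smooth near $x_0$ because $w(y)$ stays away from $t_0$ in that integral. The integral on the left is smooth and positive, and $w$ is a local diffeomorphism. It follows that $J$ is smooth at $0$, so $p$ is an even integer. This is a contradiction.
\end{proof}

\section{The form of the equation under deformations}\label{sec:deform}

We return to the setting of Section~\ref{sec:decomp} and fix a compact neighbourhood $Q_0\subset U_0$ of $\Gamma$. Let $\vartheta$ be a real function on $U$, supported in $Q_0$, of the following form:
\begin{equation}\label{theta}
\vartheta=0\ \text{ in case (i)},\qquad\vartheta\in C_c^\infty\ \text{ in case (ii)},\qquad\vartheta=\theta\circ u\ \text{ in case (iii)},
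\end{equation}
where $\theta\in C_c^\infty(\R)$. Put $u_\mu=u+\mu\vartheta$.

With this choice, $J(\delta u_\mu)$ and $J'(\delta u_\mu)$ extend holomorphically from real $\mu$ to a complex disc that does not depend on $x,y\in U$. In case (i) they are independent of $\mu$, and in case (ii) they are polynomials in $\mu$. In case (iii) we have
\[
J(\delta u_\mu)=J(\delta u)(1+\mu q)^{p-1},\qquad J'(\delta u_\mu)=J'(\delta u)(1+\mu q)^{p-2}
\]
with the bounded Lipschitz function $q(x,y)=\int_0^1\theta'(u(y)+\tau\,\delta u)\dd\tau$. For complex $\mu$ we always mean these extensions. They satisfy $|J(\delta u_\mu)|\le C|h|^{p-1}$ and $|J'(\delta u_\mu)|\le C\omega$.

For a small vector field $V\in\X(Q_0)^n$ we write
\[
Y=\mathrm{id}+V,\qquad D=\det DY,\qquad W=(DY)^{-T}\nabla u_\mu,\qquad K_V=K(\delta Y)D(x)D(y),
\]
and $B=b_0(Y,u_\mu)+b_1(Y,u_\mu)W$.

\begin{defn}
For small $(\mu,V)\in\C\times\X(Q_0)^n$ we define $\NN=\NN(\mu,V)$ on $U_0$ by
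\begin{align*}
\langle\NN,\psi\rangle&=\frac12\iint J(\delta u_\mu)\,\delta\psi\,K_V\dd\pi+\int G(Y,u_\mu)D\,\psi\dd x&&\text{if }\sigma>1,\\
\langle\NN,\psi\rangle&=\frac12\iint J'(\delta u_\mu)\,\delta W\,\delta\psi\,K_V\dd\pi+\int B\,D\,\psi\dd x&&\text{if }0<\sigma\le1,\\
\NN(x)&=\int J'(\delta u_\mu)\,\delta W\,K(\delta Y)D(y)\eta(y)\dd y+B(x)&&\text{if }\sigma\le0 .
\end{align*}
\end{defn}

\begin{lem}\label{lem:zero}
If $\mu$ and $V$ are real and small, and $u\circ Y=u_\mu$ on $U$, then $\NN(\mu,V)=0$.
\end{lem}
\begin{proof}
The map $Y$ is a $C^1$-diffeomorphism of $\R^n$ that equals the identity outside $Q_0$. Hence it preserves $Q_0$ and $U_0$, and $\eta\circ Y=\eta$. The chain rule gives $(\nabla u)\circ Y=W$. Now apply \eqref{E0} or \eqref{E1} to $\psi\circ Y^{-1}$, or evaluate \eqref{E2} at $Y(x)$, and change variables by $Y$.
\end{proof}

\begin{thm}\label{thm:holo}
The map $\NN$ is holomorphic from a neighbourhood of $0$ in $\C\times\X(Q_0)^n$ to $\Y$.
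\end{thm}
\begin{proof}
The integrands are holomorphic in $(\mu,V)$. The estimates below provide integrable majorants that are uniform for small $(\mu,V)$, so $\langle\NN,\psi\rangle$ and $\NN(x)$ are holomorphic. It therefore suffices to bound $\NN$ in $\Y$. In the first two ranges, $\psi$ denotes a bump of radius $r$ centred at $z$.

\emph{The range $\sigma>1$.} Let $H(x,y)=J(\delta u_\mu)K_V\,\eta(x)\eta(y)$, extended by zero outside $U\times U$. We compare it with the translation invariant kernel
\[
H_z(h)=J(\nabla u_\mu(z)\cdot h)\,K(DY(z)h)\,D(z)^2 .
\]
In case (iii) the first factor means $J(\nabla u(z)\cdot h)(1+\mu q(z,z))^{p-1}$. With $d=|x-z|+|y-z|$ we claim that
\begin{equation}\label{compare}
|H(x,y)-H_z(h)|\le C|h|^{1-n-\sigma}d^{\beta}\qquad(x,y\in\R^n).
\end{equation}
Both kernels are $O(|h|^{1-n-\sigma})$, so only small $d$ needs attention. Then $\eta(x)=\eta(y)=1$, and
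\[
\delta u=\nabla u(z)\cdot h+O(|h|d^\alpha),\qquad\delta Y=DY(z)h+O(|h|d^\beta).
\]
The first expansion also holds for $\vartheta$, while $D$ and $q$ differ from their values at $z$ by $O(d^\beta)$. Since $J$ is homogeneous and locally H\"older continuous with exponent $\min\{1,p-1\}$, and since $\beta<\alpha\min\{1,p-1\}$, we obtain \eqref{compare}.

The integral $\iint H_z(h)\,\delta\psi\dd x\dd y$ converges absolutely because $1<\sigma<2$. It vanishes, as one sees by integrating in $x$ for fixed $h$. Therefore
\begin{equation}\label{boundA}
\Big|\iint H\,\delta\psi\dd x\dd y\Big|\le Cr^n\int_{\R^n}|h|^{1-n-\sigma}(r+|h|)^\beta\min\Big\{1,\frac{|h|}r\Big\}\dd h\le Cr^{n+\gamma},
\end{equation}
where we used $1+\beta<\sigma<2$. The term containing $G$ is $O(r^n)$, and $r^n\le r^{n+\gamma}$.

\emph{The range $0<\sigma\le1$.} The function $W$ is bounded in $C^\beta(\overline U)$. Summing \eqref{shell} over dyadic $\rho$ and using $\beta<\sigma<1+\beta$, we get
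\begin{equation}\label{boundB}
\iint\omega K\,|h|^\beta|\delta\psi|\dd\pi\le Cr^n\sum_\rho\rho^{\beta-\sigma}\min\Big\{1,\frac\rho r\Big\}\le Cr^{n+\gamma}.
\end{equation}
This controls the double integral. By Lemma~\ref{lem:far}, the term containing $B$ is at most $Cr^{n+\min\{0,p-2\}}$. This is at most $Cr^{n+\gamma}$, since $\beta<\min\{\sigma,sp\}$ means that $\gamma<\min\{0,p-2\}$.

\emph{The range $\sigma\le0$.} Here $J'$ is homogeneous of degree $p-2>0$ and locally $\kappa$-H\"older continuous, and the functions $u$, $\vartheta$, $q$ and $Y$ are Lipschitz. Hence the kernel $J'(\delta u_\mu)K(\delta Y)D(y)\eta(y)$ satisfies \eqref{kernel} with a uniform $\Lambda$, and Lemma~\ref{lem:kernel} bounds the integral in $\Y$. By Lemma~\ref{lem:far}, the function $B$ is bounded in $C^\beta(U_0)$.
\end{proof}

\section{An estimate for the linearized operator}\label{sec:linear}

Fix a vector field $e\in C_c^\infty(\R^n,\R^n)$ with $e\cdot\nabla u>0$ on $\overline U$, and define
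\[
A:\X(Q_0)\to\Y,\qquad Av=\partial_V\NN(0,0)[ve].
\]
This operator does not depend on $\vartheta$, and it commutes with complex conjugation.

\begin{thm}\label{thm:linear}
There is a constant $C$ such that
\[
[\nabla v]_\beta\le C\big(\|Av\|_\Y+\|v\|_{C^1}\big)\qquad\text{for all }v\in\X(Q_0).
\]
\end{thm}
\begin{proof}
We may assume that $v$ is real. Put $V=ve$. The derivative of $W$ in the direction $V$ is $-Z$, where
\begin{equation}\label{Z}
Z=(DV)^T\nabla u=(e\cdot\nabla u)\nabla v+v\,(De)^T\nabla u .
\end{equation}
We extend $Z$ by zero outside $Q_0$. The derivative of $K_V$ in the same direction is
\[
\dot K[V]=\nabla K(h)\cdot\delta V+K(h)\big(\dv V(x)+\dv V(y)\big).
\]

\emph{Step 1: The range $\sigma\le0$.} Let $k_0=J'(\delta u)K\eta(y)$ and
\[
T(x)=\int k_0\,\delta Z\dd y+b_1(x,u)Z(x).
\]
Then $Av+T$ is the sum of
\[
\int J'(\delta u)\,\delta(\nabla u)\big(\nabla K(h)\cdot\delta V+K(h)\dv V(y)\big)\eta(y)\dd y
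\]
and $(V\cdot\nabla_x)b_0+\big((V\cdot\nabla_x)b_1\big)\nabla u$. The kernel in this integral satisfies \eqref{kernel} with $\Lambda=C\|v\|_{C^1}$. By Lemmas~\ref{lem:kernel} and~\ref{lem:far} we conclude that
\[
\|T\|_\Y\le\|Av\|_\Y+C\|v\|_{C^1}.
\]

For $x\in Q_0$ we have $k_0\ge c|h|^{-n-\sigma}$ whenever $h$ is small and $|\nabla u(x)\cdot h|\ge\frac12|\nabla u(x)||h|$. Moreover, $k_0\ge0$ and $b_1\ge-\partial_tf$. It follows that
\[
\int_{U\setminus B_{2r}(x)}k_0\dd y+b_1(x,u(x))\ge c\,\ell(r)
\]
for all small $r$, uniformly in $x\in Q_0$. For $\sigma<0$ this uses the hypothesis $\partial_tf\le0$, and for $\sigma=0$ it uses $\ell(r)\to\infty$. By \eqref{kernelexp} and the H\"older continuity of $b_1(\cdot,u)$, there is thus an $r_0>0$ such that
\[
\frac{|Z(x)-Z(x')|}{|x-x'|^\beta}\le C\|T\|_\Y+C\|Z\|_{L^\infty}+\frac12[Z]_\beta
\]
for $x\in Q_0$ and $|x-x'|\le r_0$. For $|x-x'|>r_0$ the quotient is at most $C\|Z\|_{L^\infty}$. We absorb $[Z]_\beta$ and solve \eqref{Z} for $\nabla v$ to obtain the assertion.

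\emph{Step 2: Rescaling for $\sigma>0$.} We follow Simon's scaling method \cite{S97}, which was adapted to stable operators in \cite{RS16}. If the estimate fails, there are real $v_j\in\X(Q_0)$ with
\[
[\nabla v_j]_\beta=1,\qquad\|Av_j\|_\Y+\|v_j\|_{C^1}\to0 .
\]
Choose $z_j\in Q_0$ and $z_j'$ with $|\nabla v_j(z_j)-\nabla v_j(z_j')|\ge\frac12r_j^\beta$, where $r_j=|z_j-z_j'|>0$. Then $r_j\to0$. Along a subsequence we have $z_j\to z$ and
\[
r_j^{-1-\beta}\big(v_j(z_j+r_jx)-v_j(z_j)-r_j\nabla v_j(z_j)\cdot x\big)\to v_\infty(x)\quad\text{in }C^1_{\mathrm{loc}}(\R^n).
\]
The limit satisfies
\begin{equation}\label{limit}
\nabla v_\infty(0)=0,\qquad[\nabla v_\infty]_\beta\le1,\qquad\nabla v_\infty\not\equiv0 .
\end{equation}
Put $\nu=\nabla u(z)$ and $V_j=v_je$. For $\psi\in C_c^\infty(\R^n)$ let $\psi_j=\psi((\cdot-z_j)/r_j)$. Then
\begin{equation}\label{small}
r_j^{-n-\gamma}\langle Av_j,\psi_j\rangle\to0 .
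\end{equation}
For $a\in\R^n$, $1\le i\le n$ and real $\varrho\in C_c^\infty(\R^n)$, the function
\[
w=\varrho*\big(\partial_iv_\infty(\cdot+a)-\partial_iv_\infty\big)
\]
is bounded together with each of its derivatives. In Steps 3 and 4 we show that it satisfies \eqref{frozen}. By Lemma~\ref{lem:liouville} every such $w$ is then constant, so that $\nabla v_\infty(x+a)-\nabla v_\infty(x)=\nabla v_\infty(a)$ for all $x$ and $a$. Consequently $m|\nabla v_\infty(a)|=|\nabla v_\infty(ma)|\le|ma|^\beta$ for every positive integer $m$. This gives $\nabla v_\infty\equiv0$, contrary to \eqref{limit}.

\emph{Step 3: The limit equation for $0<\sigma\le1$.} Let $Z_j$ be given by \eqref{Z}. Since $|\dot K[V_j]|\le C\|v_j\|_{C^1}K$, the estimate \eqref{boundB} and Lemma~\ref{lem:far} yield
\[
\langle Av_j,\psi_j\rangle=-\frac12\iint J'(\delta u)\,\delta Z_j\,\delta\psi_j\,K\dd\pi+O\big(\|v_j\|_{C^1}r_j^{n+\gamma}\big).
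\]
The functions $r_j^{-\beta}(Z_j(z_j+r_j\,\cdot)-Z_j(z_j))$ have bounded H\"older seminorms and converge locally uniformly to $(e(z)\cdot\nu)\nabla v_\infty$. We rescale the double integral and divide by $r_j^{n+\gamma}$. By \eqref{shell}, the regions $|h|<\varepsilon$ and $|h|>1/\varepsilon$ contribute $O(\varepsilon^{1+\beta-\sigma}+\varepsilon^{\sigma-\beta})$, uniformly in $j$. The remaining part of the support of $\delta\psi$ is bounded. On it the rescaled functions $r_j^{2-p}J'(\delta u)$ converge to $J'(\nu\cdot h)$ almost everywhere. They are bounded in $L^m$ for some $m>1$, by Lemma~\ref{lem:shell} if $p<2$, and so they converge in $L^1$.

Thus \eqref{small} implies that each $\partial_iv_\infty$ satisfies \eqref{frozen}. That equation is linear and translation invariant, so $w$ satisfies it too.

\emph{Step 4: The limit equation for $\sigma>1$.} Now
\[
\langle Av_j,\psi_j\rangle=\frac12\iint J(\delta u)\,\delta\psi_j\,\dot K[V_j]\dd\pi+O\big(\|v_j\|_{C^1}r_j^n\big).
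\]
Let $P_j$ be the first-order Taylor polynomial of $V_j$ at $z_j$. The kernel $\dot K[P_j]$ depends only on $h$ and is bounded by $C\|v_j\|_{C^1}K$. The argument for \eqref{compare} and \eqref{boundA} therefore shows that it contributes $O(\|v_j\|_{C^1}r_j^{n+\gamma})$.

The fields $r_j^{-1-\beta}(V_j-P_j)(z_j+r_j\,\cdot)$ converge in $C^1_{\mathrm{loc}}$ to $v_\infty e(z)$, and their derivatives are bounded by $C|x|^\beta$. After rescaling, the integrands are dominated by the integrable function $C|h|^{1-n-\sigma}(|x|+|y|)^\beta|\delta\psi|$. Hence \eqref{small} gives
\begin{equation}\label{limitA}
\iint J(\nu\cdot h)\,\delta\psi\,\dot K[V]\dd x\dd y=0\qquad\text{for all }\psi\in C_c^\infty(\R^n)
\end{equation}
with $V=v_\infty e(z)$. By linearity and translation invariance, \eqref{limitA} also holds with $V=w\,e(z)$.

For this last $V$ we integrate by parts over $\{\varepsilon<|h|<1/\varepsilon\}$. This is possible because $\dot K[V]$ is the divergence in $\R^{2n}$ of the field $K(h)(V(x),V(y))$, and $J(\nu\cdot h)$ belongs to $W^{1,1}_{\mathrm{loc}}$. The normal component of the field is at most $K|\delta V|$, so the boundary terms are $O(\varepsilon^{2-\sigma})$ and $O(\varepsilon^\sigma)$. We obtain
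\[
\iint_{\varepsilon<|h|<1/\varepsilon}\Big(J'(\nu\cdot h)\,(\nu\cdot\delta V)\,\delta\psi+J(\nu\cdot h)\,\delta(V\cdot\nabla\psi)\Big)K\dd x\dd y\to0
\]
as $\varepsilon\to0$. The second summand integrates to zero in $x$ for each fixed $h$. Since $\nu\cdot e(z)>0$, what remains is \eqref{frozen}.
\end{proof}

On thin sets the lower order term can be dropped.

\begin{cor}\label{cor:linear}
There are a compact neighbourhood $Q\subset Q_0$ of $\Gamma$ and a constant $C_0$ such that
\[
\|v\|_{C^{1,\beta}}\le C_0\|Av\|_\Y\qquad\text{for all }v\in\X(Q).
\]
\end{cor}
\begin{proof}
The compact set $\Gamma$ has empty interior. So for each $\varepsilon\in(0,1)$ it has a compact neighbourhood $Q\subset Q_0$ that contains no ball of radius $\varepsilon$. For $v\in\X(Q)$, every point is then within distance $\varepsilon$ of a point where $v$ and $\nabla v$ vanish. Hence $\|v\|_{C^1}\le2\varepsilon^\beta[\nabla v]_\beta$. For small $\varepsilon$ the claim follows from Theorem~\ref{thm:linear}.
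\end{proof}

\section{Majorants and the proof of the main theorem}\label{sec:proof}

Corollary~\ref{cor:linear} gives no information on the surjectivity of $A$, so we cannot invoke the implicit function theorem. The method of majorants needs only the lower bound, provided that a family of solutions is already at hand.

\begin{lem}\label{lem:majorant}
Let $E,F$ be complex Banach spaces, and let $\F$ be a holomorphic map from a neighbourhood of $0$ in $\C^d\times E$ to $F$. Suppose that $A=\partial_v\F(0,0)$ satisfies $\|v\|\le C_0\|Av\|$ for all $v\in E$. For small $\xi\in\R^d$ let $v(\xi)\in E$ be such that
\[
\F(\xi,v(\xi))=0,\qquad v(\xi)\to v(0)=0\quad\text{as }\xi\to0 .
\]
Then $v$ is given near $0$ by a convergent power series with coefficients in $E$.
\end{lem}
\begin{proof}
Write $\F(\xi,v)=Av-R(\xi,v)$. Then $R(0,0)=0$ and $\partial_vR(0,0)=0$, so
\begin{equation}\label{lip}
\|R(\xi,v)-R(\xi,v')\|\le C\big(|\xi|+\|v\|+\|v'\|\big)\|v-v'\|
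\end{equation}
near $0$. Together with the lower bound for $A$, this shows that $v(\xi)=O(|\xi|)$, and that $\F(\xi,\cdot)$ has at most one small zero.

We construct homogeneous polynomials $v_k:\C^d\to E$ of degree $k$ such that $P_N=v_1+\dots+v_N$ satisfies
\begin{equation}\label{taylor}
v(\xi)=P_N(\xi)+O(|\xi|^{N+1})\qquad(\xi\in\R^d).
\end{equation}
This holds for $N=0$ with $P_0=0$. If it holds for $N-1$, then \eqref{lip} gives
\[
A(v-P_{N-1})=R(\xi,P_{N-1})-AP_{N-1}+O(|\xi|^{N+1}).
\]
The left-hand side is $O(|\xi|^N)$. Hence it equals $r_N(\xi)+O(|\xi|^{N+1})$, where $r_N$ is the homogeneous part of degree $N$ of $R(\xi,P_{N-1}(\xi))$. In particular,
\[
r_N(\xi)=\lim_{\varepsilon\downarrow0}\varepsilon^{-N}A(v-P_{N-1})(\varepsilon\xi)
\]
lies in the range of $A$ for all real $\xi$, because this range is closed. The same is then true of the coefficients of $r_N$. With $v_N:=A^{-1}r_N$ we obtain \eqref{taylor}.

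Let $a_k=\sup\{\|v_k(\xi)\|:\xi\in\C^d,\ |\xi|\le1\}$. We expand $R$ as in \eqref{series}, using the norm $|\xi|+\|v\|$. Its linear part depends only on $\xi$. Therefore $a_N$ is at most the coefficient of $\tau^N$ in
\[
C_0\Big(M\tau+\sum_{m\ge2}M^m\Big(\tau+\sum_{k<N}a_k\tau^k\Big)^m\Big).
\]
The scalar equation
\[
\tilde a=C_0\Big(M\tau+\frac{M^2(\tau+\tilde a)^2}{1-M(\tau+\tilde a)}\Big)
\]
has a holomorphic solution $\tilde a(\tau)=\sum_{k\ge1}\tilde a_k\tau^k$ near $\tau=0$. Its coefficients satisfy the same recursion with equality, and the recursion has nonnegative coefficients. By induction, $a_k\le\tilde a_k$ for all $k$.

Thus $\bar v=\sum_kv_k$ converges near $0\in\C^d$. By \eqref{taylor}, the holomorphic function $\F(\xi,\bar v(\xi))$ vanishes to infinite order at $0$ along $\R^d$, and hence identically. The uniqueness of small zeros gives $v=\bar v$.
\end{proof}

We now have all the ingredients for the main result.

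\begin{proof}[Proof of Theorem~\ref{main}]
Let $Q$ be as in Corollary~\ref{cor:linear}, and choose a real $\chi\in C_c^\infty(\R^n)$ supported in $Q$ with $\chi(x_0)=1$. In \eqref{theta} we take $\vartheta=\chi$ in case (ii). In case (iii) we take $\theta$ with $\theta(t_0)=1$ and with support so close to $t_0$ that $\vartheta$ is supported in $Q$. This is possible because $t_0$ is globally regular.

For small $\xi=(\lambda,\mu)\in\R^n\times\R$ and $x\in U_0$, consider the scalar equation
\begin{equation}\label{slide}
u\big(x+\lambda\chi(x)+v\,e(x)\big)=u(x)+\mu\vartheta(x).
\end{equation}
Both sides are of class $C^{1,\alpha}$ in $(x,v)$, uniformly in $\xi$. For small $v$ the derivative of the left-hand side with respect to $v$ has a positive lower bound. Hence \eqref{slide} has a unique small solution $v=v_\xi(x)$. It vanishes outside $Q$, and we extend it by zero to $\R^n$. It satisfies $|v_\xi|\le C|\xi|$, and implicit differentiation shows that it is bounded in $C^{1,\alpha}$. Since $\beta<\alpha$, interpolation gives $v_\xi\to0$ in $\X(Q)$ as $\xi\to0$.

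By Theorem~\ref{thm:holo} the map
\[
\F(\xi,v):=\NN(\mu,\lambda\chi+ve)
\]
is holomorphic near $0\in\C^{n+1}\times\X(Q)$, and $\partial_v\F(0,0)=A$. By \eqref{slide} and Lemma~\ref{lem:zero} we have $\F(\xi,v_\xi)=0$ for small real $\xi$. Corollary~\ref{cor:linear} and Lemma~\ref{lem:majorant} now show that $\xi\mapsto v_\xi\in\X(Q)$ is real analytic near $0$. In particular, $\varphi(\lambda,\mu):=v_\xi(x_0)$ and $\nabla v_\xi(x_0)$ are real analytic functions of $\xi$. At $x=x_0$, equation \eqref{slide} reads
\begin{equation}\label{final}
u\big(x_0+\lambda+\varphi(\lambda,\mu)\,e(x_0)\big)=t_0+\mu\vartheta(x_0).
\end{equation}
From now on we restrict $\lambda$ to the hyperplane orthogonal to $e(x_0)$.

Since $e(x_0)\cdot\nabla u(x_0)>0$, the level set $\{u=t_0\}$ is a graph over this hyperplane near $x_0$. By \eqref{final} it is the graph of the analytic function $\varphi(\cdot,0)$. With $Y_\lambda=\mathrm{id}+\lambda\chi+v_{(\lambda,0)}e$ we also have
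\[
\nabla u(Y_\lambda(x_0))=DY_\lambda(x_0)^{-T}\nabla u(x_0),
\]
and the right-hand side is analytic in $\lambda$. This proves (i).

In cases (ii) and (iii) we have $\vartheta(x_0)=1$. Differentiating \eqref{final} gives $\partial_\mu\varphi(0,0)=1/(e(x_0)\cdot\nabla u(x_0))\neq0$. Hence
\[
(\lambda,\mu)\mapsto x_0+\lambda+\varphi(\lambda,\mu)\,e(x_0)
\]
is a real analytic diffeomorphism onto a neighbourhood of $x_0$. In these coordinates $u$ equals $t_0+\mu$, so $u$ is real analytic near $x_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
By Theorem~\ref{thm:GJS} we may apply Theorem~\ref{main} with $f=0$. Part (i) gives the first assertion, and part (ii) shows that (a) implies (b). Clearly (b) implies (c). Finally, (c) implies (a) by Theorem~\ref{thm:example}.
\end{proof}

\end{document}
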